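\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}[equation]{Theorem}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\cT}{\mathcal T}
\newcommand{\one}{\mathbf 1}

\title[Lacunary Bochner--Riesz Means]{The Exact Convergence Class for Lacunary\\ Bochner--Riesz Means at the Critical Index}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In every dimension $d\geq2$, the Bochner--Riesz means $S_t$ of critical order $(d-1)/2$ satisfy
\[
\Bigl|\Bigl\{\sup_k|S_{2^k}f|>1\Bigr\}\Bigr|\lesssim\int|f|\log\log\log(100+|f|)\,dx .
\]
Hence $S_{2^k}f\to f$ almost everywhere for $f\in L\log\log\log L(\T^d)$. No larger Orlicz class has this property. We find the exact class for every lacunary sequence of radii, which settles the analogue for these means of Konyagin's problem on lacunary Fourier series. The proof also gives the sharp $L\log\log L$ bound for the lacunary purely quadratic Carleson operator, answering the lacunary case of a question of Fragkos, Krause and Lacey.
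\end{abstract}

\maketitle

\section{Introduction}

Spherical summation of multiple Fourier series changes character at the order $(d-1)/2$, as Bochner \cite{Bo} discovered. For $d\geq 2$, the means of this order are
\begin{equation}\label{e:S}
S_tf(x)=\sum_{\xi\in\Z^d}\Bigl(1-\frac{|\xi|^2}{t^2}\Bigr)_+^{\frac{d-1}2}\widehat f(\xi)\,e^{2\pi i\xi\cdot x},\qquad x\in\T^d .
\end{equation}
We use the same symbol for the operator on $\R^d$ with the same multiplier. Means of any higher order converge almost everywhere for all integrable $f$. At the critical order there are these classical results.

\begin{thm}[\cite{St58,Su,St61,Ch}]
One has $S_tf\to f$ almost everywhere if $f\in L\log L\log\log L(\T^d)$, but there is an $f\in L^1(\T^d)$ whose means are unbounded almost everywhere. Each $S_t$ is of weak type $(1,1)$, uniformly in $t$.
\end{thm}

Between one radius and all radii lie the lacunary sequences, those with $t_{k+1}/t_k\geq q>1$. How much integrability is needed for $S_{t_k}f$ to converge almost everywhere?

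In one dimension the critical means are the partial sums of the Fourier series, and this is the problem of Konyagin \cite{Ko2}. He found divergence, along any prescribed sequence, in the classes $\Phi(L)$ with $\Phi(u)=o(u\log\log u)$ \cite{Ko1}. Following Do and Lacey \cite{DL} and Lie \cite{Li1}, Di Plinio \cite{DP} proved lacunary convergence in $L\log\log L\log\log\log\log L$. Lie \cite{Li2} then disproved the conjectured $L\log\log L$ bound.

We answer the question in all dimensions $d\geq2$. The answer is of a different order, and it depends on the sequence. Call $\cT\subset(0,\infty)$ \emph{$q$-lacunary} if $t'/t\geq q$ for all $t<t'$ in $\cT$, and set
\begin{gather*}
\nu(u)=\sup_{a>0}\#\bigl(\cT\cap[a,au]\bigr),\qquad u\geq1,\\
\Phi_{\cT}(u)=u\log\log\bigl(16+\nu(1+u)\bigr),\qquad u\geq0 .
\end{gather*}
A \emph{Young function} is a convex, strictly increasing function $\Phi$ on $[0,\infty)$ with $\Phi(0)=0$.

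\begin{thm}\label{t:class}
Let $d\geq2$, let $\cT=\{t_1<t_2<\cdots\}$ be an infinite lacunary sequence, and let $\Phi$ be a Young function. Then $S_{t_k}f\to f$ almost everywhere for all $f$ with $\int_{\T^d}\Phi(|f|)<\infty$ if and only if
\begin{equation}\label{e:liminf}
\liminf_{u\to\infty}\frac{\Phi(u)}{\Phi_{\cT}(u)}>0 .
\end{equation}
When \eqref{e:liminf} fails, some such $f$ has $\limsup_k|S_{t_k}f|=\infty$ almost everywhere.
\end{thm}

Thus $L\log\log\log L$ suffices for every lacunary sequence, and is exact for $t_k=2^k$. For $t_k=2^{2^k}$ the exact class is $L\log\log\log\log L$. No sequence works for all of $L^1$. The positive half of the theorem comes from a maximal inequality.

\begin{thm}\label{t:max}
Let $d\geq2$ and let $\cT$ be $q$-lacunary. On $\R^d$ and on $\T^d$,
\begin{equation}\label{e:max}
\Bigl|\Bigl\{\sup_{t\in\cT}|S_tf|>\alpha\Bigr\}\Bigr|\leq C_{d,q}\int\Phi_{\cT}\Bigl(\frac{|f|}\alpha\Bigr)dx,\qquad\alpha>0 .
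\end{equation}
\end{thm}

\begin{corollary}\label{c:N}
If $d\geq2$ and $\cT$ is a $q$-lacunary set of $N\geq16$ radii, the norm of $\max_{t\in\cT}|S_t|$ from $L^1(\R^d)$ to $L^{1,\infty}(\R^d)$ is comparable to $\log\log N$.
\end{corollary}

The closest earlier work that we know is that of Fragkos, Krause and Lacey \cite{FKL}, on the case $m=2$, $\cT=2^{\Z}$ of the operator
\[
\mathcal C_{m,\cT}f(x)=\sup_{t\in\cT}\Bigl|\mathrm{p.v.}\int_{\R}f(x-y)e^{2\pi ity^m}\frac{dy}y\Bigr| .
\]
They prove an inequality of the form \eqref{e:max} for $L(\log\log L)^2\log\log\log\log L$, show that none holds with a Young function $o(u\log\log u)$, and ask whether $L\log\log L$ is the precise endpoint. The simpler part of our proof shows that it is.

\begin{thm}\label{t:mono}
For each integer $m\geq2$ and each $q$-lacunary set $\cT$,
\[
|\{\mathcal C_{m,\cT}f>\alpha\}|\leq C_{m,q}\int_\R\frac{|f|}\alpha\log\log\Bigl(16+\frac{|f|}\alpha\Bigr)dx,\qquad\alpha>0 .
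\]
\end{thm}

The question is also asked in \cite{FKL} for the supremum over all $t$. We do not treat unrestricted suprema, for either operator.

The upper bound of \cite{FKL} is deduced from the $(1,r)$ sparse bound of Krause and Lacey \cite{KL} for a single $t$. Such a bound is also known for $S_t$, by Conde-Alonso, Culiuc, Di Plinio and Ou \cite{CCDO}. But the example in \cite{FKL} shows that no argument valid for both operators can go below $L\log\log L$. We use the method of \cite{KL} in place of its conclusion, as follows.

(1) As in \cite{Ch,CC,KL}, the bad function is sorted by the number $s$ of scales between the kernel and the bad cubes, and a $TT^*$ estimate gains a power of $2^{-s}$. As in \cite{FKL}, the function is also split by height. Letting the height depend on $s$ proves Theorem~\ref{t:mono}.

(2) The key idea of \cite{KL} is to discard, by a Carleson packing estimate, the cubes on which too many scales are active, and then to apply an inequality for orthogonal series to what is left. There it is the Rademacher--Menshov inequality. Here we cut the kernel into thin spherical shells, and show that what is left is almost a \emph{multiplicative system}: all products of distinct terms have negligible integral. Azuma's argument \cite{Az} for such systems then gives a tail bound which is doubly exponential in $s$. This is Lemma~\ref{l:main}, and it is the source of the third logarithm.

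(3) Bochner \cite{Bo} and Stein \cite{St61} obtained divergence from the rational independence of distances to lattice points. Lemma~\ref{l:dist} is a quantitative form of that independence. It supplies the multiplicative property in (2), and also the counterexamples.

\section{Lemmas}

We first record estimates for one scale of the kernel, and then an estimate for oscillatory integrals whose phase is a sum of distances.

\subsection{Notation}
Write $e(u)=e^{2\pi iu}$ and $\tilde k(y)=\overline{k(-y)}$, and let $M_{HL}$ be the Hardy--Littlewood maximal operator. Implied constants may depend on $d$, $m$ and $q$. Fix a smooth $\beta\geq0$, supported in $[1/2,2]$, with $\sum_{\ell\in\Z}\beta(2^{-\ell}r)=1$ for $r>0$. Two cases are treated together.
\begin{itemize}
\item \emph{The radial case:} $d\geq2$, $m=1$, and $\psi_\ell(y)=|y|^{-d}\beta(2^{-\ell}|y|)$.
\item \emph{The monomial case:} $d=1$, $m\geq2$, and $\psi_\ell(y)=y^{-1}\beta(2^{-\ell}y)$, which is supported in $y>0$.
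\end{itemize}
In both cases set
\[
k_{t,\ell}(y)=e(t|y|^m)\psi_\ell(y),\qquad T_{t,\ell}f=k_{t,\ell}*f,
\]
\[
T_tf=\sum_{\ell\,:\,t2^{m\ell}\geq1}T_{t,\ell}f,\qquad T_*f=\sup_{t\in\cT}|T_tf| .
\]
The sum converges absolutely for $f\in L^1$. For $n\geq0$ let
\[
\mathcal P_n=\{(t,\ell)\in\cT\times\Z:2^n\leq t2^{m\ell}<2^{n+1}\}.
\]
In $\mathcal P_n$ each $t$ occurs at most once, and each $\ell$ occurs $O(1)$ times.

Let $K_t$ be the kernel of $S_t$ on $\R^d$. Then $K_t=t^dK_1(t\,\cdot)$, and $K_1(y)$ is a positive multiple of $|y|^{1/2-d}J_{d-1/2}(2\pi|y|)$; see \cite[Ch.~IX]{St93}. So $|K_t|\lesssim t^d$ and, for a constant $c_d>0$ and all $y\neq0$,
\begin{equation}\label{e:bessel}
K_t(y)=c_d|y|^{-d}\cos\bigl(2\pi t|y|-\tfrac{d\pi}2\bigr)+O\bigl(t^{-1}|y|^{-d-1}\bigr).
\end{equation}

\subsection{Oscillatory Estimates}
The estimates of this subsection are standard; compare \cite{Ch,KL}.

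\begin{lemma}\label{l:osc}
Let $k=k_{t,\ell}$ and $R=t2^{m\ell}\geq1$. Then
\begin{gather}
\|k\|_1\lesssim1,\qquad\|\nabla k\|_1\lesssim R2^{-\ell},\qquad\|\widehat k\|_\infty\lesssim R^{-1/2},\label{e:basic}\\
|\tilde k*k(z)|\lesssim2^{-\ell d}(1+R2^{-\ell}|z|)^{-1/2}\one_{\{|z|\leq2^{\ell+2}\}}.\label{e:TT}
\end{gather}
In the radial case, for every $A>0$,
\begin{equation}\label{e:FT}
|\widehat k(\xi)|\lesssim_AR^{-\frac{d-1}2}\bigl(1+2^\ell\bigl||\xi|-t\bigr|\bigr)^{-A}.
\end{equation}
\end{lemma}

\begin{proof}
By scaling, take $\ell=0$ and $t=R$. The two $L^1$ bounds are clear.

In the radial case, let $\sigma$ be surface measure on the unit sphere. We have $\widehat\sigma(\xi)=\sum_\pm a_\pm(|\xi|)e(\pm|\xi|)$, with $|a_\pm^{(j)}(r)|\lesssim_j(1+r)^{-(d-1)/2-j}$. Integration by parts in $\widehat k(\xi)=\int e(Rr)\widehat\sigma(r\xi)\beta(r)\,dr/r$ gives
\[
|\widehat k(\xi)|\lesssim_A(1+|\xi|)^{-\frac{d-1}2}\bigl(1+\bigl||\xi|-R\bigr|\bigr)^{-A}.
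\]
Since $A$ is arbitrary, \eqref{e:FT} follows, and with it the last bound in \eqref{e:basic}. As $\widehat k$ is radial, Fourier inversion gives, for $|z|\leq4$,
\[
|\tilde k*k(z)|\lesssim\int_0^\infty\frac{(r/R)^{d-1}}{(1+|r-R|)^{2A}}(1+r|z|)^{-1/2}\,dr\lesssim(1+R|z|)^{-1/2}.
\]

In the monomial case, the bound for $\widehat k$ is the second derivative test. For $y,y+z\in[1/2,2]$, the phase $R((y+z)^m-y^m)$ has first $y$-derivative of size $R|z|$ and second derivative $O(R|z|)$. One integration by parts gives \eqref{e:TT}.
\end{proof}

\begin{lemma}\label{l:L2}
The operator $T_*$ is bounded on $L^2$.
\end{lemma}

\begin{proof}
Fix $\varphi\in C_c^\infty$ with integral one. For $(t,\ell)\in\mathcal P_n$, put $k'_{t,\ell}=k_{t,\ell}-\widehat k_{t,\ell}(0)2^{-\ell d}\varphi(2^{-\ell}\cdot)$. By \eqref{e:basic},
\[
|\widehat{k'}_{t,\ell}(\xi)|\lesssim\min\{2^\ell|\xi|,\ 2^{-n/2},\ 2^n(2^\ell|\xi|)^{-1}\}.
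\]
The squares of these bounds sum over $\mathcal P_n$ to $O((n+1)2^{-n})$. Now apply Plancherel's theorem to
\[
T_*f\lesssim\sum_{n\geq0}\Bigl[2^{-n/2}M_{HL}f+\Bigl(\sum_{\mathcal P_n}|k'_{t,\ell}*f|^2\Bigr)^{1/2}\Bigr].\qedhere
\]
\end{proof}

\subsection{Sums of Distances}
Here $d\geq2$. A list of positive numbers is \emph{$M$-separated} if, for any two entries, the larger is at least $1+1/M$ times the smaller. For a Borel function $a$ on $\R^d$, let $\|a\|_V$ be the supremum, over all lines, of $\sup|a|$ plus the total variation of $a$ on the line. Note that $\|aa'\|_V\leq\|a\|_V\|a'\|_V$.

We use van der Corput's lemma with its explicit constant \cite[Ch.~VIII, \S1.2]{St93}: if $\kappa\geq2$, and $\phi$ is real and smooth with $|\phi^{(\kappa)}|\geq\mu$ on an interval $I$, then
\begin{equation}\label{e:vdc}
\Bigl|\int_Ie(\phi)\,a\Bigr|\leq3\cdot2^\kappa\mu^{-1/\kappa}\bigl(\sup_I|a|+\operatorname{Var}_Ia\bigr).
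\end{equation}
The next bound does not depend on the number $r$ of points.

\begin{lemma}\label{l:dist}
Let $M\geq M_0(d)$ be an even integer, let $P$ be a cube of side $L$, and let $|t|L\geq e^{M^6}$. Let
\[
\Psi(x)=\sum_{j=1}^r\epsilon_j|x-y_j|,\qquad r\geq1,\quad y_j\in\R^d,\quad\epsilon_j\in\{\pm1,\pm2\}.
\]
Suppose that at each $x\in P$ with $a(x)\neq0$, the distances $|x-y_j|$ are $M$-separated, and the least of them is in $[L/M,Le^M]$. Then
\[
\Bigl|\int_Pe(t\Psi(x))a(x)\,dx\Bigr|\leq e^{-M^3}|P|\,\|a\|_V .
\]
\end{lemma}

\begin{proof}
We show that the nearest point dominates a derivative of order $\kappa=M^2$. Write $\sqrt{1-z}=\sum_{j\geq0}\gamma_jz^j$. Then $\sum|\gamma_j|=2$, and for $j\geq1$,
\[
|\gamma_j|=\binom{2j}j\frac{4^{-j}}{2j-1}\geq(2j)^{-2}.
\]
Let $v$ be a unit vector, let $\rho=|x-y|>0$, and let $\theta$ be the angle between $v$ and $y-x$. For small real $u$,
\[
|x+uv-y|=\rho\sqrt{1-e^{i\theta}u/\rho}\,\sqrt{1-e^{-i\theta}u/\rho}.
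\]
Consequently
\[
\partial_v^\kappa|x-y|=\kappa!\,\rho^{1-\kappa}\,\Gamma(\theta),\qquad\Gamma(\theta)=\sum_{j=0}^\kappa\gamma_j\gamma_{\kappa-j}e^{i(2j-\kappa)\theta}.
\]
We have $|\Gamma|\leq4$ and $|\Gamma'|\leq4\kappa$. At $\theta=\pi/2$ the product of the square roots is $\sqrt{1+u^2/\rho^2}$, so that $|\Gamma(\pi/2)|=|\gamma_{\kappa/2}|\geq\kappa^{-2}$.

Divide $P$ into $M^{10d}$ cubes of side $LM^{-10}$. Let $U$ be one of them which contains a point $x_0$ with $a(x_0)\neq0$. Relabel so that $\rho_j=|x_0-y_j|$ increases with $j$, and choose $v$ orthogonal to $x_0-y_1$. This is where $d\geq2$ is needed.

For $x\in U$ we have $|x-x_0|\leq\rho_1\kappa^{-4}$. So $|x-y_j|^{1-\kappa}$ is within a factor $2$ of $\rho_j^{1-\kappa}$, for every $j$. The angle belonging to $y_1$ is within $2\kappa^{-4}$ of $\pi/2$, and there $|\Gamma|\geq\kappa^{-2}/2$. Since $(1+1/M)^{\kappa-1}\geq2^{M-1}$, on all of $U$
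\[
|\partial_v^\kappa\Psi|\geq\kappa!\,\rho_1^{1-\kappa}\Bigl(\frac1{4\kappa^2}-16\sum_{j\geq1}2^{-j(M-1)}\Bigr)\geq\rho_1^{1-\kappa}.
\]
Apply \eqref{e:vdc} on each segment of $U$ parallel to $v$, with $\mu=|t|\rho_1^{1-\kappa}$. Here
\[
\mu^{-1/\kappa}=\rho_1(|t|\rho_1)^{-1/\kappa}\leq2Le^{M-M^4}.
\]
The projection of $U$ onto $v^\perp$ has measure at most $L^{d-1}$. Summing over $U$, we obtain the bound $6M^{10d}2^{M^2}e^{M-M^4}|P|\,\|a\|_V$, which suffices for large $M$.
\end{proof}

\section{Proof of the Maximal Inequalities}\label{s:max}

We may take $f$ real. By \eqref{e:bessel}, in the radial case
\[
|S_tf|\lesssim|T_tf|+M_{HL}f .
\]
In the monomial case, replace $e(ty^m)$ by $1$ on the scales with $t2^{m\ell}<1$, and treat $y<0$ by reflection and, for odd $m$, conjugation. This gives
\[
\mathcal C_{m,\cT}f(x)\lesssim T_*f(x)+T_*\check f(-x)+H_*f(x)+M_{HL}f(x),
\]
where $\check f(x)=f(-x)$, and $H_*$ is the maximal Hilbert transform.

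Let $\Phi_*=\Phi_\cT$ in the radial case, and $\Phi_*(u)=u\log\log(16+u)$ in the monomial case. Since $\nu(uv)\leq\nu(u)+\nu(v)$ and $\nu(u)\leq1+\log u/\log q$,
\begin{equation}\label{e:doubling}
u\leq\Phi_*(u)\lesssim u+u^2,\qquad\Phi_*(u+v)\lesssim\Phi_*(u)+\Phi_*(v).
\end{equation}
By homogeneity, Theorem~\ref{t:max} on $\R^d$ and Theorem~\ref{t:mono} both follow from
\begin{equation}\label{e:goal}
|\{T_*f>C\}|\lesssim\int\Phi_*(|f|)\,dx
\end{equation}
for a sufficiently large constant $C$.

Take the Calder\'on--Zygmund decomposition $f=g+b$ at height one. Thus $\|g\|_2^2\lesssim\|f\|_1$ and $b=\sum_{Q\in\mathcal B}b_Q$, where $\mathcal B$ is a family of disjoint dyadic cubes with $\sum|Q|\leq\|f\|_1$. Each $b_Q$ is supported on $Q$, has integral zero, and satisfies $\|b_Q\|_1\lesssim|Q|$ and $|b_Q|\leq|f|+2^d$. In particular $\int\Phi_*(|b|)\lesssim\int\Phi_*(|f|)$. Let $\mathcal B_j$ consist of the cubes in $\mathcal B$ of side $2^j$, and put
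\[
b_j=\sum_{Q\in\mathcal B_j}b_Q,\qquad\omega_j=\sum_{Q\in\mathcal B_j}|Q| .
\]
Then
\begin{gather}
\|b_j\|_1\lesssim\omega_j,\qquad\sum_j\omega_j\leq\|f\|_1,\label{e:sum}\\
\int_U|b_j|\lesssim|U|\quad\text{for every cube $U$ of side at least $2^j$}.\label{e:local}
\end{gather}

The main lemma is a large deviation estimate for a single radius. It is essential that the set $F_s$ does not depend on that radius.

\begin{lemma}\label{l:main}
Consider the radial case. Let $s$ be a sufficiently large integer, and let $M=M_s=2\lfloor2^{s/200}\rfloor$. There is a set $F_s$, with $|F_s|\lesssim M^{-1/4}\|f\|_1$, that has the following property. Let $t>0$, let $\mathcal L$ be a finite set of integers $\ell$ with $t2^\ell\geq e^{M^6}$, and let $h_\ell$ be real functions with $|h_\ell|\leq|b_{\ell-s}|$. Then
\[
\Bigl|\Bigl\{x\notin F_s:\Bigl|\sum_{\ell\in\mathcal L}T_{t,\ell}h_\ell(x)\Bigr|>12M^{-1/8}\Bigr\}\Bigr|
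\lesssim2^{sd}e^{-M^{1/4}}\sum_{\ell\in\mathcal L}\omega_{\ell-s}.
\]
\end{lemma}

\begin{proof}[Proof of \eqref{e:goal}, assuming Lemma~\ref{l:main}]
Lemma~\ref{l:L2} takes care of $g$. Fix a large constant $s_0$. The set $\bigcup_{Q\in\mathcal B}2^{s_0+3}Q$ has measure $O(\|f\|_1)$, and off this set
\[
T_tb=\sum_{s\geq s_0}\ \sum_{n\geq0}\ \sum_{\ell\,:\,(t,\ell)\in\mathcal P_n}T_{t,\ell}b_{\ell-s}.
\]
Define heights $H_s\in[2,\infty]$ by
\[
H_s=\begin{cases}\sup\{u\geq1:\nu(u)\leq\exp(M_s^{1/8})\}&\text{in the radial case},\\[2pt]
\bigl(2^{2^{s/32}}\bigr)^{1/2}&\text{in the monomial case},\end{cases}
\]
and set $h_{s,\ell}=b_{\ell-s}\one_{\{|b|\leq H_s\}}$. When $n>2^{s/32}$, we split $b_{\ell-s}$ into $h_{s,\ell}$ and the remainder. The terms then fall into five groups. We estimate the supremum over $t\in\cT$ of each group.

\smallskip
\emph{The terms with $n\leq s/2$.} The cancellation of $b_Q$ and \eqref{e:basic} give $\|T_{t,\ell}b_{\ell-s}\|_1\lesssim2^{n-s}\omega_{\ell-s}$. Summing over $\mathcal P_n$, $n$ and $s$, we see that this group is $O(\|f\|_1)$ in $L^1$.

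\smallskip
\emph{The terms with $s/2<n\leq2^{s/32}$.} Split the kernel in \eqref{e:TT} at $|z|=2^{\ell-s/4}$, and use \eqref{e:local} on both parts. This yields
\[
\|T_{t,\ell}b_{\ell-s}\|_2^2\leq\|b_{\ell-s}\|_1\,\|\tilde k_{t,\ell}*k_{t,\ell}*b_{\ell-s}\|_\infty\lesssim(2^{-sd/4}+2^{-s/8})\,\omega_{\ell-s}.
\]
For fixed $s$ and $n$, bound the supremum over $t$ by the square sum over $\mathcal P_n$, whose $L^2$ norm is $O(2^{-s/16}\|f\|_1^{1/2})$. There are at most $2^{s/32}$ values of $n$. So this group is $O(\|f\|_1^{1/2})$ in $L^2$.

\smallskip
\emph{The terms $T_{t,\ell}(b_{\ell-s}-h_{s,\ell})$ with $n>2^{s/32}$.} For every $t$, their sum is dominated by $\sum_s\sum_\ell\psi_\ell*(|b_{\ell-s}|\one_{\{|b|>H_s\}})$. The inequality $H_s<u$ forces $s\lesssim\log\log\nu(u)$ in the radial case, and $s\lesssim\log\log u$ in the monomial case. So the $L^1$ norm of this group is at most a constant times
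\[
\int|b|\cdot\#\{s\geq s_0:H_s<|b|\}\,dx\lesssim\int\Phi_*(|b|)\,dx\lesssim\int\Phi_*(|f|)\,dx .
\]

\smallskip
\emph{The terms $T_{t,\ell}h_{s,\ell}$ with $n>2^{s/32}$ and $2^n>H_s^2$.} By \eqref{e:basic},
\[
\|T_{t,\ell}h_{s,\ell}\|_2^2\lesssim2^{-n}H_s\,\omega_{\ell-s}\leq2^{-n/2}\omega_{\ell-s}.
\]
Use square sums again. As $\sum_s\sum_{n>2^{s/32}}2^{-n/4}<\infty$, this group is $O(\|f\|_1^{1/2})$ in $L^2$.

\smallskip
Chebyshev's inequality disposes of these four groups. In the monomial case nothing else remains.

\smallskip
\emph{The terms $T_{t,\ell}h_{s,\ell}$ with $n>2^{s/32}$ and $2^n\leq H_s^2$.} For fixed $s$ and $t$, let $\mathcal L(s,t)$ be the set of $\ell$ which occur here and have $\omega_{\ell-s}\neq0$. It is finite, because the cubes of $\mathcal B$ have bounded size. Since $6/200<1/32$ and $s_0$ is large, its elements satisfy $t2^\ell\geq2^{2^{s/32}}\geq e^{M_s^6}$.

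Each $\ell$ lies in $\mathcal L(s,t)$ for at most $4\exp(M_s^{1/8})$ radii $t$. Indeed, if $H_s<\infty$, these radii satisfy $1\leq t2^\ell\leq H_s^3$, so their number is at most $4\nu(H_s^{3/4})$. If $H_s=\infty$, then $\#\cT\leq\exp(M_s^{1/8})$.

Apply Lemma~\ref{l:main} for every $s\geq s_0$ and $t\in\cT$. By \eqref{e:sum}, the union of all the sets $F_s$ and all the level sets has measure at most a constant times
\[
\sum_{s\geq s_0}\Bigl(M_s^{-1/4}+2^{sd}\exp\bigl(M_s^{1/8}-M_s^{1/4}\bigr)\Bigr)\|f\|_1\lesssim\|f\|_1 .
\]
Off this union, the last group is bounded, for all $t\in\cT$, by $12\sum_sM_s^{-1/8}\lesssim1$. This proves \eqref{e:goal}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:max} on $\T^d$, and of sufficiency in Theorem~\ref{t:class}]
We use the usual transference. Let $p$ be a trigonometric polynomial. Take a smooth $\chi$ with $\one_{[0,1]^d}\leq\chi\leq\one_{[-1,2]^d}$. The multiplier of $S_t$ is bounded and continuous, so for each $t$
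\[
S_t\bigl(p\,\chi(\cdot/L)\bigr)-\chi(\cdot/L)S_tp\to0\quad\text{uniformly on $\R^d$, as $L\to\infty$}.
\]
Apply the inequality on $\R^d$ to $p\,\chi(\cdot/L)$, divide by $L^d$, and let $L\to\infty$ through the integers. We get \eqref{e:max} on $\T^d$ for $p$, with the supremum over any finite subset of $\cT$.

Suppose that $\int_{\T^d}\Phi_\cT(|f|)<\infty$. Truncate $f$, and approximate its bounded part in $L^2$. By \eqref{e:doubling}, this produces trigonometric polynomials $p_i$ with $\int\Phi_\cT(|f-p_i|/\alpha)\to0$ for each $\alpha>0$. Every $S_t$ maps $L^1$ to $L^\infty$, so the inequality passes to $f$, and then to all of $\cT$. Finally,
\[
\limsup_k|S_{t_k}f-f|\leq\sup_k|S_{t_k}(f-p_i)|+|f-p_i|,
\]
and the right side tends to zero in measure as $i\to\infty$. Under \eqref{e:liminf}, this applies to every $f$ with $\int\Phi(|f|)<\infty$.
\end{proof}

\section{Proof of Lemma~\ref{l:main}}

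We begin by pruning the dyadic cubes, in the manner of \cite{KL}. For a dyadic cube $P$ of side $2^\ell$, set
\[
\alpha_P=\frac1{|P|}\int_{5P}|b_{\ell-s}| .
\]
The packing estimate that we need is immediate from \eqref{e:sum}:
\begin{equation}\label{e:pack}
\sum_{P\text{ of side }2^\ell}\alpha_P|P|\lesssim\omega_{\ell-s}.
\end{equation}
Therefore the set
\[
F_s=\Bigl\{\sum_P\alpha_P\one_P>M^{1/4}\Bigr\},
\]
in which the sum runs over all dyadic cubes, has measure $O(M^{-1/4}\|f\|_1)$. Say that $P$ is \emph{kept} if $P\not\subset F_s$. Ancestors of kept cubes are kept, and
\begin{equation}\label{e:kept}
\sum_{P'\supseteq P}\alpha_{P'}\leq M^{1/4}\qquad\text{if $P$ is kept}.
\end{equation}
Let $G_\ell$ be the union of the kept cubes of side $2^\ell$. It contains the complement of $F_s$.

Next, cut the kernel along the shells
\[
A_i=\{y:(1+1/M)^i\leq|y|<(1+1/M)^{i+1}\},\qquad i\in\Z .
\]
Split $\sum_{\ell}T_{t,\ell}h_\ell$ according to the residue of $\ell$ modulo $3$, the parity of $i$, and real and imaginary parts. If the sum exceeds $12M^{-1/8}$ in modulus, one of these twelve pieces exceeds $M^{-1/8}$ in modulus.

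So assume that $\mathcal L$ lies in one residue class. Let $\mathcal I$ be the finite set of those $i$, of a fixed parity, for which $A_i$ meets $\{2^{\ell-1}\leq|y|\leq2^{\ell+1}\}$ for some $\ell\in\mathcal L$. This $\ell=\ell(i)$ is unique, is nondecreasing in $i$, and takes each value $O(M)$ times. With $a_i=\psi_{\ell(i)}\one_{A_i}$, and a fixed $\gamma\in\{0,\pm\pi/2,\pi\}$, define
\[
X_i(x)=\one_{G_{\ell(i)}}(x)\int\cos(2\pi t|x-y|+\gamma)\,a_i(x-y)\,h_{\ell(i)}(y)\,dy .
\]
The indicators equal one off $F_s$. Writing $\omega=\sum_{\ell\in\mathcal L}\omega_{\ell-s}$, it is enough to prove
\begin{equation}\label{e:tail}
\Bigl|\Bigl\{\sum_{i\in\mathcal I}X_i>M^{-1/8}\Bigr\}\Bigr|\lesssim2^{sd}e^{-M^{1/4}}\omega .
\end{equation}

There are two pointwise bounds,
\begin{equation}\label{e:small}
|X_i|\lesssim M^{-1},\qquad\sum_{i\in\mathcal I}|X_i|\lesssim M^{1/4}.
\end{equation}
For the first, cover $x-A_i$ by $O(M^{d-1})$ cubes of side $2^{\ell(i)}/M$. Since $M\leq2^s$, \eqref{e:local} applies to each of them. For the second, let $P\ni x$ be the dyadic cube of side $2^\ell$. The sum of $|X_i(x)|$ over $\ell(i)=\ell$ is $O(\alpha_P)$ if $P$ is kept, and is zero otherwise. Now use \eqref{e:kept}.

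Put $\eta=M^{3/8}$, and form the Riesz product
\[
\Pi=\prod_{i\in\mathcal I}(1+\eta X_i).
\]
For an exactly multiplicative system, $\Pi-1$ would have integral zero. We have this substitute.

\begin{proposition}\label{p:riesz}
For $s$ sufficiently large, $\bigl|\int_{\R^d}(\Pi-1)\,dx\bigr|\lesssim\omega$.
\end{proposition}

\begin{proof}
Expand $\Pi-1$ as the sum of $\eta^rX_{i_1}\cdots X_{i_r}$ over $r\geq1$ and $i_1<\dots<i_r$. Such a product is supported on the kept cubes of side $L=2^{\ell(i_1)}$. Fix one of them, $P$. For $i\geq i_1$ in $\mathcal I$, let $P(i)\supseteq P$ be the dyadic cube of side $2^{\ell(i)}$. These cubes are kept, so all the indicators in the product equal one on $P$.

Write $X_{i_j}$ as an integral in the variable $y_j$, and integrate first in $x\in P$. The inner integral is
\begin{equation}\label{e:inner}
\int_Pa(x)\prod_{j=1}^r\cos(2\pi t|x-y_j|+\gamma)\,dx,\qquad a(x)=\prod_{j=1}^ra_{i_j}(x-y_j).
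\end{equation}
It vanishes unless $y_j\in5P(i_j)$ for all $j$. The product of cosines is an average of unimodular multiples of the functions $e(t\sum_j\pm|x-y_j|)$.

Where $a(x)\neq0$, the distances $|x-y_j|$ are $M$-separated, because the $i_j$ are distinct and have the same parity. The least distance lies in $[L/2,2L]$. Along any line, $|x-y_j|$ is monotone on each of two half-lines, so that $\|a\|_V\leq\prod_jC2^{-\ell(i_j)d}$. Thus Lemma~\ref{l:dist} applies to \eqref{e:inner}. Integrating in the $y_j$, we get
\[
\Bigl|\int_PX_{i_1}\cdots X_{i_r}\,dx\Bigr|\leq e^{-M^3}|P|\prod_{j=1}^rC\alpha_{P(i_j)}.
\]
Multiply by $\eta^r$, and sum over $r$ and $i_2,\dots,i_r$, holding $i_1$ and $P$ fixed. By \eqref{e:kept}, the result is at most
\[
e^{-M^3}C\eta\,\alpha_P|P|\prod_{i\in\mathcal I,\ i>i_1}(1+C\eta\alpha_{P(i)})
\leq C\eta\exp\bigl(C'\eta M^{5/4}-M^3\bigr)\alpha_P|P| .
\]
Each $P$ is associated with $O(M)$ values of $i_1$, and $\eta M^{5/4}=M^{13/8}$. So for large $M$ the total contribution of $P$ is at most $\alpha_P|P|$. The proposition follows from \eqref{e:pack}.
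\end{proof}

We conclude as in \cite{Az}. By \eqref{e:small}, $|\eta X_i|\leq1/2$ and $\eta^2\sum X_i^2\lesssim1$. Since $1+u\geq e^{u-u^2}$ for $|u|\leq1/2$,
\[
\Pi\gtrsim\exp\Bigl(\eta\sum_{i\in\mathcal I}X_i\Bigr)>0 .
\]
All the $X_i$ vanish outside the set
\[
W=\bigcup_{\ell\in\mathcal L}\ \bigcup_{Q\in\mathcal B_{\ell-s}}2^{s+3}Q,\qquad|W|\lesssim2^{sd}\omega .
\]
As $\eta M^{-1/8}=M^{1/4}$, the left side of \eqref{e:tail} is at most a constant times
\[
e^{-M^{1/4}}\int_W\Pi\,dx=e^{-M^{1/4}}\Bigl(|W|+\int_{\R^d}(\Pi-1)\,dx\Bigr)\lesssim2^{sd}e^{-M^{1/4}}\omega .
\]
This proves \eqref{e:tail}, and with it Lemma~\ref{l:main}. \qed

\section{Proof of Divergence}

Following Stein \cite{St61}, we first treat a point mass. Let $D_t$ be the kernel of $S_t$ on $\T^d$.

\begin{lemma}\label{l:lower}
There is a constant $c>0$ with this property. If $\tau_1<\dots<\tau_N$ is $q$-lacunary and $\tau_1\geq q^N$, then
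\[
\bigl|\bigl\{x\in\T^d:\max_{k\leq N}|D_{\tau_k}(x)|\geq c\log\log N\bigr\}\bigr|=1-o(1)
\]
as $N\to\infty$, uniformly in the choice of the $\tau_k$.
\end{lemma}

\begin{proof}
Let $P=[-\frac12,\frac12]^d$, $J=\lfloor(\log N)^{1/(2d)}\rfloor$ and $M=2J^{2d+3}$. For large $N$,
\begin{equation}\label{e:NM}
e^M\geq6N,\qquad|\tau_k-\tau_{k'}|\geq(q-1)q^N\geq e^{M^6}\quad(k\neq k').
\end{equation}
The letter $z$ will denote points of $\Z^d$. Let $G$ be the set of $x\in P$ such that $|x|\geq1/M$ and the distances $|x-z|$, $|z|\leq3J$, are $M$-separated.

If the pair $z\neq z'$ violates separation at $x$, then $\bigl||x-z|^2-|x-z'|^2\bigr|\lesssim J^2/M$. This confines $x$ to a slab of width $O(J^2/M)$. Hence $|P\setminus G|\lesssim1/J$. Also, $G$ is defined by $O(J^{2d})$ inequalities of degree at most two, so $\|\one_G\|_V\lesssim J^{2d}$.

\smallskip
\emph{Expansion of the kernel.} Let $t\geq1$ and $\ell\geq1$. By \eqref{e:FT}, the periodization of $k_{t,\ell}$ has squared $L^2(\T^d)$ norm
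\[
\sum_{\xi\in\Z^d}|\widehat k_{t,\ell}(\xi)|^2\lesssim(t2^\ell)^{1-d}\,t^{d-1}\leq2^{-\ell}.
\]
With \eqref{e:bessel}, this shows that the periodization of $K_t\,\beta(2^{-\ell}|\cdot|)$ is $O(2^{-\ell/2})$ in $L^2(\T^d)$. Let $\chi_j=1-\sum_{\ell>j}\beta(2^{-\ell}|\cdot|)$. The periodizations of $K_t\chi_j$ therefore converge in $L^2(\T^d)$, at the rate $2^{-j/2}$. Their limit is $D_t$, since $\widehat K_t$ is bounded and continuous, so that $\widehat{K_t\chi_j}\to\widehat K_t$ pointwise.

Choose $j$ with $N\leq2^j<2N$, and use \eqref{e:bessel} once more. On $G$,
\begin{equation}\label{e:expand}
D_{\tau_k}=\sum_{|z|\leq5N}w_z\cos\theta_{k,z}+E_k,
\end{equation}
where $w_z(x)=c_d\chi_j(x-z)|x-z|^{-d}$, $\theta_{k,z}(x)=2\pi\tau_k|x-z|-d\pi/2$, and
\begin{gather*}
\|E_k\|_{L^2(G)}\lesssim N^{-1/2}+\tau_k^{-1}M^{d+1}\lesssim N^{-1/2},\\
\sum_z\sup_Gw_z\lesssim M^d+\log N=N^{o(1)}.
\end{gather*}

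\smallskip
\emph{Averaging over the radii.} Let $Z=\{z:|z|\leq J\}$, so that $\#Z\lesssim\sqrt{\log N}$. Define
\[
W_k=\prod_{z\in Z}(1+\cos\theta_{k,z}),\qquad0\leq W_k\leq2^{\#Z}=N^{o(1)}.
\]
Fix $|z'|\leq5N$, and expand $W_k$ and $W_k\cos\theta_{k,z'}$ in exponentials. The constant terms are $1$ and $\frac12\one_Z(z')$, respectively. The other terms are multiples of $e(\tau_k\Psi)$, where
\[
\Psi(x)=\sum_{z\in Z\cup\{z'\}}\epsilon_z|x-z|,\qquad\epsilon_z\in\{0,\pm1,\pm2\}\text{ not all zero}.
\]
The coefficients do not depend on $k$ or $x$, and their moduli sum to at most $2^{\#Z}$.

On $G$, the distances in $\Psi$ lie in $[1/M,6N]$ and are $M$-separated. For $|z'|\leq3J$, separation is part of the definition of $G$. For $|z'|>3J$, we use in addition that $|x-z'|\geq5J/2$, while $|x-z|\leq3J/2$ for $z\in Z$. So by \eqref{e:NM}, Lemma~\ref{l:dist} applies with $a=\one_G$ and $t=\tau_k-\tau_{k'}$, for $k\neq k'$. It gives
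\[
\Bigl\|\frac1N\sum_{k=1}^Ne(\tau_k\Psi)\Bigr\|_{L^2(G)}^2\lesssim\frac1N+e^{-M^3}J^{2d}\lesssim\frac1N .
\]
Combine this with \eqref{e:expand}. Up to errors of size $N^{-1/2+o(1)}$ in $L^2(G)$,
\[
\frac1N\sum_{k=1}^NW_k=1,\qquad\frac1N\sum_{k=1}^NW_kD_{\tau_k}=\frac12\sum_{z\in Z}w_z .
\]
The last sum is $\gtrsim\log J\gtrsim\log\log N$ everywhere on $G$. Since $W_k\geq0$, the lemma follows from Chebyshev's inequality.
\end{proof}

\begin{proof}[Proof of necessity in Theorem~\ref{t:class}]
Removing finitely many radii changes $\nu$ by a bounded amount, so assume $t_1\geq1$. Let $\Lambda(U)=\Phi_\cT(U)/U$, which tends to infinity with $U$. We claim that for large $U$ there are a trigonometric polynomial $V$ and a finite set $\cT'\subset\cT$ such that
\begin{equation}\label{e:V}
\begin{gathered}
\|V\|_1\leq3^d,\qquad\|V\|_\infty\leq U,\\
\bigl|\bigl\{\max_{t\in\cT'}|S_tV|\geq c'\Lambda(U)\bigr\}\bigr|=1-o(1)\qquad(U\to\infty),
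\end{gathered}
\end{equation}
where $c'>0$ is independent of $U$.

Let $u=c_0U^{1/d}$, with $c_0$ small. A product $V_0$ of de la Vall\'ee Poussin kernels, with $\widehat V_0=1$ on $[-2u,2u]^d$, satisfies the two norm bounds. Put $N=\lfloor\nu(u)/2\rfloor$. Since $\nu(1+U)\leq(d+1)\nu(u)$ for large $U$, we have $\log\log N\gtrsim\Lambda(U)$.

Choose $\sigma_1<\dots<\sigma_{2N}\leq u\sigma_1$ in $\cT$. Set $p=\lfloor\sigma_1\rfloor$ and $V(x)=V_0(px)$. For $1\leq k\leq N$, the radii $\tau_k=\sigma_{N+k}/p$ lie in $[q^N,2u]$, and so
\[
S_{\sigma_{N+k}}V(x)=D_{\tau_k}(px).
\]
The map $x\mapsto px$ preserves measure on $\T^d$. Thus \eqref{e:V} follows from Lemma~\ref{l:lower}.

Now suppose that \eqref{e:liminf} fails. For $i\geq1$, we choose inductively $U_i$, the corresponding $V_i$ and $\cT'_i$, and a coefficient $\lambda_i$. Given the earlier choices, let
\[
B_i=i\Bigl(1+\sum_{j<i}\lambda_j\|\widehat V_j\|_{\ell^1}\Bigr),
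\]
and let $C_i\geq1$ bound $\|D_t\|_\infty$ for all $t\in\bigcup_{j<i}\cT'_j$. Set $\lambda_i=B_i/\Lambda(U_i)$, with $U_i$ chosen so that
\[
\lambda_i\leq\frac{2^{-i}}{C_i},\qquad B_i\frac{\Phi(U_i)}{\Phi_\cT(U_i)}\leq2^{-i},
\]
and so that the set in \eqref{e:V} has measure at least $1-2^{-i}$.

Let $f=\sum_i\lambda_iV_i$. Since $\Phi$ is convex and $2^i\lambda_i|V_i|\leq U_i$,
\[
\int\Phi(|f|)\leq\sum_i2^{-i}\int\Phi(2^i\lambda_i|V_i|)\leq\sum_i\lambda_i\frac{\Phi(U_i)}{U_i}\|V_i\|_1\leq3^d .
\]
For $t\in\cT'_i$, the terms with $j<i$ contribute at most $B_i/i$ to $|S_tf|$, and those with $j>i$ contribute at most $3^d$. Hence, off a set of measure $2^{-i}$,
\[
\max_{t\in\cT'_i}|S_tf|\geq(c'-1/i)B_i-3^d .
\]
The right side tends to infinity. By the Borel--Cantelli lemma, $\limsup_k|S_{t_k}f|=\infty$ almost everywhere.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:N}]
The upper bound is Theorem~\ref{t:max}, as $\nu\leq N$. For the lower bound we may take $N$ large and, by dilation, $\min\cT=1$. The transference in \S\ref{s:max} bounds the weak type norm on $\T^d$ by a multiple of the norm on $\R^d$. Apply Lemma~\ref{l:lower} to the largest $\lfloor N/2\rfloor$ radii, and test on a product of de la Vall\'ee Poussin kernels of sufficiently high degree.
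\end{proof}

\end{document}
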